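\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Opening Lengths of Random Oracle Vector Commitments\\ with Unrestricted Verifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies how short the openings of a vector commitment can be when its only source of security is a random oracle. We prove that an $O(\lambda)$-bit commitment to $n$ symbols of $\lambda$ bits, with binding error $2^{-\lambda}$ against quasi-polynomially many queries, requires openings of $(1-o(1))\lambda\ln n$ bits. Merkle trees are therefore optimal to within a factor of $1.45$. The verifier may be fully adaptive and may make any polynomial number of queries. First, we show that the queries shared by two oracle algorithms with short inputs can be recovered from a few of those queries, however many there are in total. Second, we use this result to turn binding into a lower bound on the information that openings have in common, and we add up that bound over all scales. Finally, we extend the conclusion to randomized verifiers and to accumulators.
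\end{abstract}

\section{Introduction}\label{sec:intro}

Vector commitments are a basic tool in cryptography. They let a party publish a short digest of a long vector and later prove the value of any one entry \citep{CF13}. They are used directly, in authenticated data structures, and as components of succinct proofs. The classical construction from a hash function is the tree of \citet{Mer89}. With $\lambda$-bit hash values and $n$ entries, an opening consists of $\lambda\log_2 n$ bits. Algebraic assumptions remove the factor $\log n$, and it is natural to ask whether some other use of a hash function can remove it too. This paper shows that none can, when the hash function is modeled as a random oracle and adversaries are limited only in their number of queries.

The main difficulty is that the length of an opening says little about the work done by the verifier. A short opening can be expanded into polynomially many adaptive queries. Two openings can then share a large and irregular set of queries, and describing that set can take far more bits than the openings contain. An argument that spends even one bit per query gives nothing for such verifiers.

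We present two main results. First, in Section \ref{sec:cover}, we prove a covering theorem. Consider two algorithms that make $Q$ queries each, on inputs of $s$ bits that may depend on the oracle in any way. For $\delta$ at least a constant multiple of $\log Q$, a third algorithm can find all their shared queries with about $2^\delta Q$ queries of its own, after being told only $O(1+s/\delta)$ of them on average. The third algorithm asks for points that it considers likely, an idea due to \citet{IR89} and refined by \citet{BM09}. The new ingredient is the bound on the number of points it must be told. That bound rests on an inclusion-exclusion identity which compares three orders of reading the oracle.

Our second main result, in Section \ref{sec:length}, is the lower bound $(1-o(1))\lambda\ln n$. We show that the queries shared among any $m$ openings must carry about $m\lambda$ bits of information, since otherwise one of the $m$ positions can be opened to a false value. Shared information is stored twice. It follows that the entropy per opening rises by about $\lambda$ whenever the number of openings under consideration is divided by $e$. The covering theorem makes the bookkeeping cost of both steps negligible. The forgery embeds the real oracle in one of $m$ coordinates of a conditioned experiment, in the spirit of \citet{Raz98}, and the counting step uses Shearer's inequality \citep{CGFS86}.

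Earlier lower bounds restrict the scheme or concern another cost. \citet{TT05} prove logarithmic bounds for authenticated data structures in which hashing follows a directed acyclic graph. \citet{HNY22} bound the length of random oracle arguments and subvector commitments, for non-adaptive verifiers and a strengthened, salted form of security. Closest to this paper is the recent work of \citet{CKMMP26}, who show that Merkle trees minimize the \emph{number of queries} of a deterministic verifier. For the reason given above, a lower bound on queries does not itself bound the length of an opening. Other results concern algebraic constructions \citep{CFGG22} or the cost of updates \citep{TB23,AAAG26}. To our knowledge, ours is the first bound of order $\lambda\log n$ on opening length that assumes nothing about the structure of the scheme.

Section \ref{sec:setup} defines the model. Sections \ref{sec:cover} and \ref{sec:length} present the two main results, Section \ref{sec:ext} gives extensions, and Section \ref{sec:conc} concludes with what remains open. The appendix contains the proofs for Sections \ref{sec:cover} and \ref{sec:length}.

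\section{Setup}\label{sec:setup}

The oracle $\Or$ is a uniformly random function from a finite set $\mathcal U$ to $\{0,1\}^w$. Neither $\mathcal U$ nor $w$ is restricted. All random variables take finitely many values. We write $\log$ for the binary logarithm, and $H$, $I$ and $D(\cdot\Vert\cdot)$ for entropy, mutual information and relative entropy, in bits.

A \emph{vector commitment} for $n\ge2$ symbols consists of two oracle algorithms. The prover takes $\omega$, which consists of a vector $x=(x_1,\dots,x_n)$ and coins. It returns a commitment $c\in\{0,1\}^\kappa$ and openings $\pi_1,\dots,\pi_n\in\{0,1\}^\ell$. The verifier takes a tuple $(c,i,x_i,\pi_i)$ and accepts or rejects. It is deterministic until Section \ref{sec:ext}. The scheme has \emph{completeness error} $\alpha$ if, for every $x$ and $i$, the honest tuple is rejected with probability at most $\alpha$.

The \emph{honest execution} on $\omega$ runs the prover and then verifies all $n$ openings. Let $q$ be its number of queries. We pad with repeated queries, so that every algorithm makes a fixed, positive number of them. In particular, $q\ge n$.

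The scheme is \emph{$(t,\varepsilon)$-binding} if every adversary making at most $t$ queries wins the following game with probability at most $\varepsilon$. The adversary outputs $(\omega,i,x_i',\pi_i')$. It wins if $x_i'\ne x_i$ and the verifier accepts both $(c,i,x_i,\pi_i)$ and $(c,i,x'_i,\pi'_i)$, where $c$ and $\pi_i$ are computed honestly from $\omega$. The running time of the adversary is not limited. Ordinary position binding against $t+q$ queries, where the adversary may choose $c$ freely, implies this property. Our lower bound therefore applies to that notion as well.

The leading example is the binary Merkle tree with $w$-bit hash values and symbols. It has $\kappa=w$, $\ell=w\lceil\log n\rceil$ and $\alpha=0$. Winning the game produces a collision among at most $t+2q$ queries, so the tree is $(t,(t+2q)^22^{-w})$-binding for every $t$.

\section{Covering Shared Queries}\label{sec:cover}

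This section concerns two arbitrary oracle algorithms and does not involve commitments. A \emph{program} is a deterministic algorithm that receives an input and makes adaptive queries, possibly with repetitions. We use the same letter for a program and for the random set of points it queries.

\subsection{Assumptions}

\begin{assumption}\label{as:cover}
Programs $A$ and $B$ have inputs $Z_A$ and $Z_B$, which are jointly distributed with $\Or$.

(i) Each program makes a fixed number of queries, at most $Q$, where $Q\geq2$.

(ii) $H(Z_B)\le s$ and $I(Z_A,Z_B;\Or)\le s$.

(iii) The parameter $\delta$ satisfies $\delta\ge174\log Q$.
\end{assumption}

Part (ii) holds if the two inputs together have at most $s$ bits. It also holds if $Z_B$ has at most $s$ bits and $Z_A$ is independent of the oracle, whatever the length of $Z_A$. We will need both cases.

\subsection{Construction}

Let $u_1,u_2,\dots$ be the queries of $A$, in order. The \emph{cover} of $(A,B)$ at level $\delta$ has one stage for each of them. Before stage $r$ it has queried a set $C_{r-1}$, where $C_0=\emptyset$. Its history $E_{r-1}$ consists of the messages and oracle answers it has received. Stage $r$ has three steps.
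\begin{enumerate}
\item Form the set of likely points $T_r=\{u:\P[u_r=u\mid E_{r-1}]\ge2^{-\delta}\}$.
\item Receive the message $y_r$. It equals $u_r$ if $u_r\in B\setminus(C_{r-1}\cup T_r)$, and is blank otherwise. A message that is not blank is a \emph{hint}.
\item Obtain $C_r$ from $C_{r-1}$ by adding $T_r$ and the hint, if there is one. Query the points of $C_r\setminus C_{r-1}$ in a fixed order.
\end{enumerate}
Let $Y$ be the sequence of messages and $C$ the final set. Then $C$ is a function of $(Y,\Or)$, it has at most $Q(2^\delta+1)$ points, and
\begin{equation}\label{eq:invariant}
\{u_1,\dots,u_r\}\cap B\subseteq C_r\qquad\text{for every }r.
\end{equation}

Let $N$ be the number of hints. The \emph{pointer list} $p$ records, for each hint, its stage $r$ and its first position among the queries of $B$. Given $p$, either program can supply all the messages without help from the other.

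\subsection{Number of Hints}

To see why there should be few hints, note that each one adds at least $\delta$ bits to the entropy of the history. On the other hand, the history is determined by $Z_B$, the pointers and oracle answers. This suggests that $\delta\,\E N$ is of order at most $s+H(p)$. The suggestion could fail if the answers received by the cover were far from uniform. A hint might, for instance, reveal an earlier private query of $A$ together with its answer.

The proof rules this out using \eqref{eq:invariant}. A point queried at stage $r$ is new to $A$, or is not queried by $B$, or both. On each of these three events the answer is close to uniform, as can be seen by reading the oracle in a suitable order. Inclusion-exclusion then controls the answer itself, although the cover never learns which event occurred.

\begin{theorem}[Covering]\label{thm:cover}
Suppose Assumption \ref{as:cover} holds. Then
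\[
\E N\le\frac{58s}{\delta}+1\qquad\text{and}\qquad H(p)\le\Big(\frac{174s}{\delta}+6\Big)\log Q.
\]
\end{theorem}

The size of $A\cap B$ does not appear. By taking $\delta$ much larger than $\log Q$, the pointers can be made to cost a small fraction of $s$.

\section{Opening Length}\label{sec:length}

We now return to vector commitments. We first identify the information shared by a set of openings, and then derive the lower bound.

\subsection{Assumptions}

\begin{assumption}\label{as:vc}
Let $\lambda$ be a positive integer and $\gamma\in(0,1/2]$.

(i) The alphabet has at least $2^\lambda$ symbols, and $\lambda\le\kappa\le n\lambda$.

(ii) The scheme has completeness error $\alpha$ and is $(t,2^{-\lambda})$-binding.

(iii) With $\rho=\kappa/\lambda+\log q$, we have $\min\{\lambda,\log t\}\ge10^7\gamma^{-3}\rho\log^3q$.
\end{assumption}

Part (iii) is the only condition on the efficiency of the scheme. If $\kappa=O(\lambda)$ and $q$ is polynomial in $\lambda$, then for fixed $\gamma$ and large $\lambda$ it asks only for security against $2^{O(\log^4\lambda)}$ queries. If $t=2^{\Omega(\lambda)}$, it allows commitments of nearly $\lambda^2$ bits. We have not optimized the numerical constants.

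We restrict the alphabet to $2^\lambda$ symbols. From now on $x$ is uniform, the coins are honestly drawn, and $\omega$ is independent of $\Or$.

\subsection{Shared Information}\label{sec:shared}

We use covers at two levels,
\[
\delta_0=\lceil700\gamma^{-1}\rho\log q\rceil,\qquad \delta_1=\lceil9000\gamma^{-2}\delta_0\log^2q\rceil .
\]

First, fix a position $i$. Let $A$ be the honest execution on $\omega$, and let $B$ be the verifier on $(c,i,x_i,\pi_i)$. Let $C^i$ and $p_i$ be the final set and pointer list of their cover at level $\delta_0$, which we call \emph{cover $i$}. Since $B\subseteq A$, the set $C^i$ contains every query of this verifier. Moreover, by \eqref{eq:invariant}, cover $i$ reaches each of them no later than the honest execution does. This will tell a forger, in time, which answers must be genuine. Define the \emph{extended opening}
\[
\tau_i=(x_i,\pi_i,p_i).
\]
Let $G_i$ be the program that takes $(c,\tau_i)$, runs the verifier, reads off the messages from $p_i$, and runs cover $i$. Its query set is $C^i$. We pad it with repetitions to exactly $q_1=q2^{\delta_0+1}$ queries.

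Second, fix $S\subseteq\{1,\dots,n\}$ with $m$ elements, and label them $0,\dots,m-1$. If $m\ge2$, each of the $\lceil\log m\rceil$ binary digits of the label splits $S$ into two nonempty parts. For each split, let $A$ and $B$ be the concatenations of the programs $G_i$ over the two parts, and form their cover at level $\delta_1$. Let $Y_S$ collect the messages of these covers, let $P_S$ collect their pointer lists, and let $C_S$ be the union of their final sets. All three are empty if $m\le1$. The set $C_S$ is a function of $(Y_S,\Or)$. Any two labels differ in some digit, so
\begin{equation}\label{eq:disjoint}
C^i\cap C^j\subseteq C_S\qquad\text{for all distinct }i,j\in S.
\end{equation}

For intuition, consider a second honest execution with the same $c$ and $Y_S$ as the first. By \eqref{eq:disjoint}, its $m$ openings use disjoint parts of the oracle outside $C_S$. The cost of forcing this agreement is $H(c,Y_S\mid\Or)$ bits, and some position bears at most a $1/m$ share of it. A forger pays that share and invents all other oracle answers. Binding then requires the share to be about $\lambda$.

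\begin{theorem}[Information Forced by Binding]\label{thm:forge}
Suppose Assumption \ref{as:vc} holds and $\ell\le\lambda\ln n$. Then, for every set $S$ of $m$ positions,
\[
H(Y_S\mid\Or,c)\ge(1-2\alpha-2\gamma)m\lambda-\kappa .
\]
\end{theorem}

Given the oracle, the commitment and the pointers, every hint in $Y_S$ can be computed from either of two different extended openings. Deleting a fraction $\gamma$ of the openings therefore destroys only a fraction $\gamma^2$ of the hints. To state the consequence, write $\tau_S=(\tau_i)_{i\in S}$ and $h(S)=H(\tau_S\mid\Or,c)$.

\begin{theorem}[Redundancy]\label{thm:thin}
Suppose Assumption \ref{as:vc} holds and $\ell\le\lambda\ln n$. Let $S$ be a set of $m$ positions, and let $J$ keep each element of $S$ independently with probability $1-\gamma$. Then
\[
\frac{\E\, h(J)}{1-\gamma}\ge h(S)+\gamma H(Y_S\mid\Or,c)-\gamma^2(\kappa+m\lambda).
\]
\end{theorem}

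\subsection{Lower Bound}

Together, the last two theorems show that each round of deletions raises the entropy per opening by about $\gamma\lambda$. There is room for about $\gamma^{-1}\ln(n\lambda/\kappa)$ rounds, and the entropy per opening never exceeds $\ell+2\lambda$. This gives our main result.

\begin{theorem}[Opening Length]\label{thm:main}
Suppose Assumption \ref{as:vc} holds. Then
\[
\ell\ge(1-2\alpha-4\gamma)\,\lambda\ln\frac{n\lambda}{\kappa}-4\lambda .
\]
\end{theorem}

The following form allows a direct comparison with Merkle trees.

\begin{corollary}[Optimality of Merkle Trees]\label{cor:merkle}
Consider a sequence of vector commitments with $\lambda$-bit symbols, where $\lambda\to\infty$, $n\to\infty$, $\kappa=O(\lambda)$, $\alpha=o(1)$ and $\log q=o(\lambda^{1/4})$. Suppose that, for some constant $a$, each scheme is $(t,(t+2q)^a2^{-\lambda})$-binding for every $t$. Then
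\[
\ell\ge(1-o(1))\,\lambda\ln n .
\]
\end{corollary}

The Merkle tree with $\lambda$-bit hash values has this security with $a=2$, and its openings have $\lambda\lceil\log n\rceil$ bits. The optimal length is thus $\Theta(\lambda\log n)$. Asymptotically, no scheme saves more than a fraction $1-\ln2<0.31$ of the Merkle opening, even if its verifier makes $2^{\lambda^{1/5}}$ queries.

\section{Extensions}\label{sec:ext}

We describe two settings that reduce to the one above.

\subsection{Randomized Verifiers}

Suppose the verifier uses fresh coins on each call, and the probabilities defining completeness and binding include those coins. Let the symbols have $\lambda$ bits, and let $R$ be the least odd integer with $R\ge18(\kappa+\ell+2\lambda+\log n+1)$. Draw $R$ independent coin strings, and let a new verifier take the majority of the $R$ decisions.

For a fixed oracle there are $n2^{\kappa+\lambda+\ell}$ input tuples. By Hoeffding's inequality, all their acceptance frequencies are within $1/6$ of the acceptance probabilities, except with probability at most $n2^{\kappa+\lambda+\ell+1}e^{-R/18}\le2^{-\lambda}$. We can therefore fix the coin strings so that this accuracy holds for all but a $2^{-\lambda}$ fraction of oracles. For those oracles, the old verifier agrees with each decision of the new one with probability at least $1/3$.

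The new scheme has the same lengths and at most $Rq$ queries. Its completeness error is at most $3\alpha+2^{-\lambda}$, and it is $(t,9\varepsilon+2^{-\lambda})$-binding whenever the old one is $(t,\varepsilon)$-binding. If $\ell\le\lambda\ln n$, then $\log R=O(\log\lambda)$ in the setting of Corollary \ref{cor:merkle}. The corollary therefore holds for randomized verifiers. This reduction is available because our bound tolerates verifiers with many queries.

\subsection{Accumulators}

An accumulator \citep{BdM93} maps a set to a short digest and gives each member a witness. Consider one without a trapdoor, so that an adversary who chooses the set and the coins should be unable to produce a witness for a non-member. Suppose the universe has at least $n2^\lambda$ elements. Accumulating $\{(i,x_i):1\le i\le n\}$ gives a vector commitment, and winning the binding game gives a witness for the non-member $(i,x_i')$. Theorem \ref{thm:main} and Corollary \ref{cor:merkle} therefore bound the length of membership witnesses, even for static sets.

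\section{Conclusion}\label{sec:conc}

We showed that vector commitments built from a random oracle need openings of order $\lambda\log n$, whatever the structure of the verifier. Three questions are not settled here. The best leading constant lies between $\ln2$ and $1$, in units of $\lambda\log_2 n$. Our forgery uses symbols of $\lambda$ bits, so it does not cover commitments to single bits. Finally, Assumption \ref{as:vc}(iii) excludes commitments of $\lambda^2$ bits or more.

\appendix

\section{Proofs}

\subsection{Preliminary Lemmas}

The \emph{history} of a program consists of its input and the answers it has received. A query is \emph{new} if the program has not made it before. The \emph{deficiency} of a new query is $D(\nu\Vert\upsilon)$, where $\nu$ is the conditional law of the answer given the history and $\upsilon$ is uniform on $\{0,1\}^w$. Equivalently, it is $w$ minus the entropy of $\nu$. The first two lemmas are standard.

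\begin{lemma}\label{lem:def}
For a program with input $Z$, the expected total deficiency of its new queries is at most $I(Z;\Or)$.
\end{lemma}

\begin{proof}
Deficiencies are nonnegative, so we may extend the program until it has queried all of $\mathcal U$. By the chain rule, the expected total is then $w|\mathcal U|-H(\Or\mid Z)=I(Z;\Or)$.
\end{proof}

\begin{lemma}[Shearer's Inequality]\label{lem:shearer}
Let $X=(X_1,\dots,X_k)$, and let $J$ be an independent random set containing each index with probability at least $\beta$. Then $\E_JH(X_J)\ge\beta H(X)$.
\end{lemma}

\begin{proof}
For fixed $J$ we have $H(X_J)\ge\sum_{j\in J}H(X_j\mid X_1,\dots,X_{j-1})$. Average over $J$.
\end{proof}

Let $\varphi(z)=(1+z)\ln(1+z)-z$ for $z\ge-1$. This function is convex, vanishes at $0$, and increases on $[0,\infty)$. Also,
\begin{equation}\label{eq:kl}
D(\nu\Vert\upsilon)=(\log e)\,2^{-w}\sum_{a\in\{0,1\}^w}\varphi\big(2^w\nu(a)-1\big).
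\end{equation}

\begin{lemma}\label{lem:phi}
If $z_1,z_2,z_3$ and $z_1+z_2-z_3$ are all at least $-1$, then $\varphi(z_1+z_2-z_3)\le9\sum_{j=1}^3\varphi(z_j)$.
\end{lemma}

\begin{proof}
The ratio $\varphi(z)/z^2=\int_0^1(1-\theta)(1+\theta z)^{-1}\,\mathrm d\theta$ is decreasing. It equals $1$ at $z=-1$ and exceeds $1/3$ at $z=1$. Hence $\varphi(|z|)\le\varphi(z)\le3\varphi(|z|)$ for $z\ge-1$, and $\varphi(3z)\le9\varphi(z)$ for $z\ge0$. Using convexity in the second step,
\[
\varphi(z_1+z_2-z_3)\le3\varphi\Big(\sum_j|z_j|\Big)\le\sum_j\varphi(3|z_j|)\le9\sum_j\varphi(z_j).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

Let $\sigma=s+H(p)$ and $Z=(Z_A,Z_B,p)$. Then $I(Z;\Or)\le\sigma$ and $H(Z_B,p)\le\sigma$. Consider three programs with input $Z$, each of which carries out the cover.
\begin{itemize}
\item[$\Pi_1$:] For each $r$ in turn, compute $u_r$, obtain $y_r$ from $u_r$ and $p$, perform stage $r$, and then query $u_r$.
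\item[$\Pi_2$:] Run $B$. Obtain the messages from its queries and $p$, and perform all stages.
\item[$\Pi_3$:] Run $B$, and then run $\Pi_1$.
\end{itemize}
Let $E$ be the final history of the cover. We bound $H(E)$ from both sides.

\subsubsection*{Step 1: the answers are nearly uniform}

Fix $r$ and $k$. Condition on a history $\eta$ of the cover at which it is about to make the $k$th query of stage $r$. This history includes $y_r$ and determines the point $u$ to be queried. Define
\[
F_1=\{u\notin\{u_1,\dots,u_{r-1}\}\},\qquad F_2=\{u\notin B\},\qquad F_3=F_1\cap F_2 .
\]
Since $u\notin C_{r-1}$, \eqref{eq:invariant} shows that $F_1$ or $F_2$ occurs. Thus
\begin{equation}\label{eq:ie}
1=\one_{F_1}+\one_{F_2}-\one_{F_3}.
\end{equation}

Let $\mathcal H_j$ be the history of $\Pi_j$ when it reaches this query. It determines $\eta$ and $\one_{F_j}$, and the query is new for $\Pi_j$ exactly when $F_j$ occurs. Let $\xi_j$ be its deficiency for $\Pi_j$ on $F_j$, and let $\xi_j=0$ otherwise. For $a\in\{0,1\}^w$, put
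\[
X_j(a)=\one_{F_j}\big(2^w\,\P[\Or(u)=a\mid\mathcal H_j]-1\big),\qquad z_j(a)=\E[X_j(a)\mid\eta]\ge-1.
\]
By \eqref{eq:kl} and Jensen's inequality,
\[
\E[\xi_j\mid\eta]=(\log e)2^{-w}\sum_a\E[\varphi(X_j(a))\mid\eta]\ge(\log e)2^{-w}\sum_a\varphi(z_j(a)).
\]
Moreover, $z_j(a)=\E[\one_{F_j}(2^w\one_{\{\Or(u)=a\}}-1)\mid\eta]$. So \eqref{eq:ie} gives
\[
z_1(a)+z_2(a)-z_3(a)=2^w\,\P[\Or(u)=a\mid\eta]-1 .
\]
By Lemma \ref{lem:phi} and \eqref{eq:kl}, the entropy of $\Or(u)$ given $\eta$ is at least $w-9\,\E[\xi_1+\xi_2+\xi_3\mid\eta]$.

Now average over $\eta$ and sum over $(r,k)$. Different queries of the cover correspond to different queries of $\Pi_j$, so by Lemma \ref{lem:def} each $\xi_j$ contributes at most $\sigma$ in total. Hence the answers contribute at least $w\,\E|C|-27\sigma$ to the chain rule for $H(E)$.

\subsubsection*{Step 2: lower bound on $H(E)$}

A hint lies outside $T_r$, so every possible hint has probability less than $2^{-\delta}$ given $E_{r-1}$. Therefore $H(y_r\mid E_{r-1})\ge\delta\,\P[y_r\text{ is a hint}]$. Together with Step 1,
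\begin{equation}\label{eq:lower}
H(E)\ge\delta\,\E N+w\,\E|C|-27\sigma .
\end{equation}

\subsubsection*{Step 3: upper bound on $H(E)$}

Let $L$ be the list of queries and answers of $B$. The program $\Pi_2$ uses only $(Z_B,p)$, makes $|B\cup C|$ new queries, and computes $(E,L)$. Hence
\[
H(E,L)\le\sigma+w\,\E|B\cup C| .
\]
Next, run $\Pi_1$ and then $B$. Since $A\cap B\subseteq C$, the new queries in the second part are exactly the points of $B\setminus C$. The final history $\mathcal H$ of $\Pi_1$ determines $E$, and $(\mathcal H,L)$ determines the answers to these new queries. By the chain rule and Lemma \ref{lem:def},
\[
H(L\mid E)\ge H(L\mid\mathcal H)\ge w\,\E|B\setminus C|-\sigma .
\]
Subtracting the last two displays gives
\begin{equation}\label{eq:upper}
H(E)\le w\,\E|C|+2\sigma .
\end{equation}

\subsubsection*{Step 4: conclusion}

By \eqref{eq:lower} and \eqref{eq:upper}, $\delta\,\E N\le29(s+H(p))$. The list $p$ consists of $N$ pairs from $\{1,\dots,Q\}^2$ followed by an end marker, so
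\[
H(p)\le(\E N+1)\log(Q^2+1)\le3(\E N+1)\log Q .
\]
Since $87\log Q\le\delta/2$, we obtain $\delta\,\E N\le29s+\delta(\E N+1)/2$. This is the bound on $\E N$, and the bound on $H(p)$ follows from the last display.\qed

\subsection{Cost of the Covers}

\begin{lemma}\label{lem:cost}
Suppose Assumption \ref{as:vc} holds and $\ell\le\lambda\ln n$. Let $S$ be a set of $m$ positions.

(i) $H(p_i)\le\gamma\lambda$ for every $i$.

(ii) $H(P_S)\le\gamma^2(\kappa+m\lambda)/2$.

(iii) The honest execution, the covers $i\in S$ and the covers defining $Y_S$ together make at most $t-q_1$ distinct queries.
\end{lemma}

\begin{proof}
Note that $\delta_0\le701\gamma^{-1}\rho\log q$. Assumption \ref{as:vc}(iii) thus gives $12\log q\le\gamma\lambda$ and $48\delta_0\le\gamma^2\lambda$.

(i) Here $Z_A=\omega$ is independent of $\Or$, and $Z_B=(c,x_i,\pi_i)$ has $\kappa+\lambda+\ell\le2\rho\lambda$ bits. Theorem \ref{thm:cover} applies with $s=2\rho\lambda$, $Q=q$ and $\delta=\delta_0$. It gives $H(p_i)\le\frac{348}{700}\gamma\lambda+6\log q\le\gamma\lambda$.

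(ii) For each split take $Q=nq_1$, so that $\log Q\le2\delta_0$ and $\delta_1\ge174\log Q$. Both inputs are functions of $(c,\tau_S)$. By (i),
\[
H(c,\tau_S)\le\kappa+m(\lambda+\ell+\gamma\lambda)\le3(\kappa+m\lambda)\log q,
\]
and we take the right side as $s$. There are at most $\min\{m,2\log q\}$ splits. Theorem \ref{thm:cover} gives
\[
H(P_S)\le\frac{2088\,\delta_0\log^2q}{\delta_1}(\kappa+m\lambda)+12m\delta_0\le\frac{\gamma^2}{4}(\kappa+m\lambda)+\frac{\gamma^2}{4}m\lambda .
\]

(iii) The number of queries, plus $q_1$, is at most $3Q+nQ(2^{\delta_1}+1)\le2^{\delta_1+4\delta_0+2}$. The exponent is at most $9007\gamma^{-2}\delta_0\log^2q$, which is at most $\log t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:forge}}

We define an ideal experiment that contains a forgery, and compare it with a real adversary for each $i\in S$.

\subsubsection*{Step 1: the ideal experiment}

Draw $(\omega,\Or)$. Run the honest execution and the covers of Lemma \ref{lem:cost}(iii), obtaining $(c,Y_S)$. Let $\Gamma$ be the set of points queried, and let $V$ consist of $\omega$ and these queries with their answers. Then $C_S\subseteq\Gamma$. Given $V$, the oracle is uniform outside $\Gamma$, because $V$ is the history of a program whose input is independent of $\Or$.

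Draw $\omega'$ from the conditional law of $\omega$ given $(\Or,c,Y_S)$, independently of $\omega$ given these variables. Primes denote objects computed from $(\omega',\Or)$. This pair has the same law as $(\omega,\Or)$. Moreover $c'=c$ and $Y_S'=Y_S$, and hence $C_S'=C_S$.

Let $Z'=(\omega',(p_i')_{i\in S})$. Since $\omega'$ is independent of $\Or$,
\[
I(\omega';\omega,\Or)=I(\omega';\omega\mid\Or)\le H(c,Y_S\mid\Or).
\]
The pairs $(V,\Or)$ and $(\omega,\Or)$ determine each other. By Lemma \ref{lem:cost}(i),
\begin{equation}\label{eq:budget}
I(Z';V)+I(Z';\Or\mid V)=I(Z';\omega,\Or)\le\kappa+H(Y_S\mid\Or,c)+m\gamma\lambda .
\end{equation}
Let $\beta_i=\P[x_i'=x_i]$. The symbols $x_i$ are independent and uniform on $2^\lambda$ values, so Fano's inequality gives
\begin{equation}\label{eq:fano}
I(Z';V)\ge I(x';x)\ge\sum_{i\in S}I(x_i';x_i)\ge\sum_{i\in S}(\beta_i\lambda-1).
\end{equation}

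\subsubsection*{Step 2: assigning queries to positions}

Define a program $\Pi$ with input $(V,Z')$. For $r=1,\dots,q$ it does the following.
\begin{enumerate}
\item Compute the $r$th query $u_r'$ of the honest execution on $\omega'$.
\item For each $i\in S$ in turn, perform stage $r$ of cover $i$. The message is $u_r'$ if stage $r$ appears in $p_i'$, and is blank otherwise.
\item Query $u_r'$.
\end{enumerate}
Points of $\Gamma$ are answered from $V$ and do not count as new. A new query \emph{belongs to $i$} if it is made by cover $i$ in the second step. Each new query belongs to at most one position, and that position is known before the answer is received.

Let $\Delta_i$ be the expected total deficiency of the queries belonging to $i$. Apply Lemma \ref{lem:def}, conditionally on $V$, to the oracle outside $\Gamma$. This gives
\begin{equation}\label{eq:split}
\sum_{i\in S}\Delta_i\le I(Z';\Or\mid V).
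\end{equation}

We claim that in the ideal experiment every query $u$ of the verifier on $(c',i,x_i',\pi_i')$ lies in $\Gamma$ or belongs to $i$. Indeed, let $r$ be the first index with $u_r'=u$. By \eqref{eq:invariant}, cover $i$ queries $u$ at or before stage $r$. So $\Pi$ first asks for $u$ through some cover $j\in S$, and not in its third step. If $j\ne i$, then \eqref{eq:disjoint} for the primed execution gives $u\in C_S'=C_S\subseteq\Gamma$. If $j=i$, then $u$ lies in $\Gamma$ or belongs to $i$. This proves the claim.

Let $W_i$ be the event that all of the following hold: $c'=c$; $x_i'\ne x_i$; the verifier accepts position $i$ in both executions; and each of its queries for position $i$ in the second execution lies in $\Gamma$ or belongs to $i$. This event is determined by the final history of $\Pi$. By the claim and completeness,
\begin{equation}\label{eq:ideal}
\P[W_i]\ge1-2\alpha-\beta_i .
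\end{equation}

\subsubsection*{Step 3: the adversary}

Fix $i\in S$. The adversary draws $\omega$ and computes $V$ with the real oracle. It draws $Z'$ from its ideal conditional law given $V$, which requires no queries, and runs $\Pi$. A new query that belongs to $i$ is sent to the real oracle. Any other new query is answered by a draw from the ideal conditional law of the answer given the history. The adversary gives up if the history has ideal probability zero. Otherwise it outputs $(\omega,i,x_i',\pi_i')$.

Cover $i$ makes at most $q_1$ queries. By Lemma \ref{lem:cost}(iii), the adversary makes at most $t$. If $W_i$ occurs, then every answer used in the two verifications came from the real oracle, and the adversary wins. Writing $\mathbb Q_i$ for the law of the history in this experiment, binding gives $\mathbb Q_i[W_i]\le2^{-\lambda}$.

Let $\mathbb Q$ be the ideal law of the history. The two laws have the same conditional distributions at every step, except at queries belonging to $i$. There the answer under $\mathbb Q_i$ is uniform, because the adversary has not sent that point to the real oracle before. The chain rule gives $D(\mathbb Q\Vert\mathbb Q_i)=\Delta_i$. By data processing, applied to the indicator of $W_i$, and by \eqref{eq:ideal},
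\begin{equation}\label{eq:cost}
\Delta_i\ge\lambda\,\P[W_i]-1\ge(1-2\alpha-\beta_i)\lambda-1 .
\end{equation}

\subsubsection*{Step 4: conclusion}

Combine \eqref{eq:budget}, \eqref{eq:fano}, \eqref{eq:split} and \eqref{eq:cost}. The terms $\beta_i$ cancel, leaving
\[
\kappa+H(Y_S\mid\Or,c)+m\gamma\lambda\ge m\big((1-2\alpha)\lambda-2\big).
\]
The theorem follows because $\gamma\lambda\ge2$.\qed

\subsection{Proof of Theorem \ref{thm:thin}}

Condition on a value of $(\Or,c,P_S)$, and write $H_*$ for entropy under this conditioning. The number of hints and their stages are now fixed, so we identify $Y_S$ with the list of hints.

Every program $G_i$ makes exactly $q_1$ queries. The pointer of a hint therefore identifies it as a specified query of $G_i$ and as a specified query of $G_j$, for two distinct positions $i,j\in S$. Call these positions its \emph{holders}. The hint is a function of $\tau_i$, and also a function of $\tau_j$.

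Let $Y^J$ be the list of hints with a holder in $J$. It is a function of $\tau_J$, so for each fixed $J$,
\[
H_*(\tau_J)=H_*(Y^J)+H_*(\tau_J\mid Y^J)\ge H_*(Y^J)+H_*(\tau_J\mid Y_S).
\]
Each hint is kept with probability $1-\gamma^2$, and each position with probability $1-\gamma$. Apply Lemma \ref{lem:shearer} to both terms. Since $H_*(\tau_S\mid Y_S)=H_*(\tau_S)-H_*(Y_S)$,
\[
\E_JH_*(\tau_J)\ge(1-\gamma^2)H_*(Y_S)+(1-\gamma)H_*(\tau_S\mid Y_S)=(1-\gamma)\big(H_*(\tau_S)+\gamma H_*(Y_S)\big).
\]
Average over $(\Or,c,P_S)$. Conditioning on $P_S$ lowers an entropy by an amount between $0$ and $H(P_S)$. Hence
\[
\frac{\E\,h(J)}{1-\gamma}\ge h(S)+\gamma H(Y_S\mid\Or,c)-2H(P_S),
\]
and Lemma \ref{lem:cost}(ii) completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $M=n\lambda/\kappa$, so that $1\le M\le n$. The claim is immediate if $\ell>\lambda\ln n$ or $1-2\alpha-4\gamma\le0$, so assume neither holds.

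For $\theta\in(0,1]$, let $S_\theta$ contain each position independently with probability $\theta$, and put
\[
g(\theta)=\frac{\E\,h(S_\theta)}{\theta n}.
\]
By subadditivity and Lemma \ref{lem:cost}(i), $0\le g(\theta)\le\ell+2\lambda$. For a fixed set $S$ of $m$ positions, Theorems \ref{thm:forge} and \ref{thm:thin} give
\[
\frac{\E\,h(J)}{1-\gamma}\ge h(S)+\gamma(1-2\alpha-3\gamma)m\lambda-2\gamma\kappa .
\]
Average over $S=S_\theta$ and divide by $\theta n$. As $J$ then has the law of $S_{(1-\gamma)\theta}$,
\begin{equation}\label{eq:step}
g\big((1-\gamma)\theta\big)\ge g(\theta)+\gamma(1-2\alpha-3\gamma)\lambda-\frac{2\gamma\lambda}{\theta M}.
\end{equation}

Let $K\ge1$ be the least integer with $(1-\gamma)^K<1/M$. Since $-\ln(1-\gamma)\le\gamma/(1-\gamma)$, we have $\gamma K\ge(1-\gamma)\ln M$. Sum \eqref{eq:step} over $\theta=(1-\gamma)^k$ for $0\le k<K$. Because $(1-\gamma)^{K-1}M\ge1$, the last terms add up to at most $2\gamma\lambda\sum_{j\ge0}(1-\gamma)^j=2\lambda$. Thus
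\[
\ell+2\lambda\ge(1-\gamma)(1-2\alpha-3\gamma)\lambda\ln M-2\lambda\ge(1-2\alpha-4\gamma)\lambda\ln M-2\lambda .
\]
This is the claimed bound.\qed

\subsection{Proof of Corollary \ref{cor:merkle}}

Pad the commitment so that $\kappa\ge\lambda$. Choose $\gamma\to0$ slowly enough that $\gamma^{-4}\log^4q=o(\lambda)$. Set
\[
\log t=\lceil\gamma^{-4}\log^4q\rceil,\qquad\lambda'=\lfloor\lambda-a\log(t+2q)\rfloor=(1-o(1))\lambda ,
\]
where we may take $a\geq 0$. The scheme is $(t,2^{-\lambda'})$-binding, and $\kappa/\lambda'+\log q=O(\log q)$. So Assumption \ref{as:vc} eventually holds with $\lambda'$ in place of $\lambda$. Theorem \ref{thm:main} gives $\ell\ge(1-o(1))\lambda(\ln n-O(1))-4\lambda$, and the claim follows since $n\to\infty$.\qed

\begin{thebibliography}{99}

\bibitem[Abusalah et~al.(2026)]{AAAG26}
Abusalah, H., G. Anthoine, G. Avitabile, and E. Giunta (2026): ``Lower Bounding Update Frequency in Short Accumulators and Vector Commitments,'' in \emph{EUROCRYPT 2026}, 184--213.

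\bibitem[Barak and Mahmoody(2009)]{BM09}
Barak, B., and M. Mahmoody (2009): ``Merkle Puzzles Are Optimal: An $O(n^2)$-Query Attack on Any Key Exchange from a Random Oracle,'' in \emph{CRYPTO 2009}.

\bibitem[Benaloh and de~Mare(1993)]{BdM93}
Benaloh, J., and M. de Mare (1993): ``One-Way Accumulators: A Decentralized Alternative to Digital Signatures,'' in \emph{EUROCRYPT 1993}.

\bibitem[Catalano and Fiore(2013)]{CF13}
Catalano, D., and D. Fiore (2013): ``Vector Commitments and Their Applications,'' in \emph{PKC 2013}.

\bibitem[Catalano et~al.(2022)]{CFGG22}
Catalano, D., D. Fiore, R. Gennaro, and E. Giunta (2022): ``On the Impossibility of Algebraic Vector Commitments in Pairing-Free Groups,'' in \emph{TCC 2022}.

\bibitem[Christ et~al.(2026)]{CKMMP26}
Christ, M., O. Korten, T. Malkin, N. Mazor, and S. Patel (2026): ``Merkle Trees Minimize Verifier Complexity in the ROM,'' arXiv:2611.33508.

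\bibitem[Chung et~al.(1986)]{CGFS86}
Chung, F. R. K., R. L. Graham, P. Frankl, and J. B. Shearer (1986): ``Some Intersection Theorems for Ordered Sets and Graphs,'' \emph{Journal of Combinatorial Theory, Series A}, 43, 23--37.

\bibitem[Haitner et~al.(2022)]{HNY22}
Haitner, I., D. Nukrai, and E. Yogev (2022): ``Lower Bound on SNARGs in the Random Oracle Model,'' in \emph{CRYPTO 2022}.

\bibitem[Impagliazzo and Rudich(1989)]{IR89}
Impagliazzo, R., and S. Rudich (1989): ``Limits on the Provable Consequences of One-Way Permutations,'' in \emph{STOC 1989}.

\bibitem[Merkle(1989)]{Mer89}
Merkle, R. C. (1989): ``A Certified Digital Signature,'' in \emph{CRYPTO 1989}.

\bibitem[Raz(1998)]{Raz98}
Raz, R. (1998): ``A Parallel Repetition Theorem,'' \emph{SIAM Journal on Computing}, 27, 763--803.

\bibitem[Tamassia and Triandopoulos(2005)]{TT05}
Tamassia, R., and N. Triandopoulos (2005): ``Computational Bounds on Hierarchical Data Processing with Applications to Information Security,'' in \emph{ICALP 2005}.

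\bibitem[Tas and Boneh(2023)]{TB23}
Tas, E. N., and D. Boneh (2023): ``Vector Commitments with Efficient Updates,'' Cryptology ePrint Archive, Paper 2023/1830.

\end{thebibliography}

\end{document}
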